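# Orlov's dimension conjecture for ruled surfaces, cubic threefolds, complexity-one torus actions and F-regular varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Orlov conjectured that the Rouquier dimension of the derived category of a smooth quasi-projective variety equals the dimension of the variety. We prove this for all rational and birationally ruled surfaces, for blow-ups of projective space at any finite set of points, for complex cubic threefolds, for varieties with a torus action of complexity one in characteristic zero, and for projective globally F-regular varieties. For an arbitrary smooth projective $n$-fold we improve Rouquier's upper bound $2n$ to $2n-1$.

## 1. Introduction

We work over an algebraically closed field $k$ and write $D(X)=D^b(\operatorname{coh}X)$. For $G\in D(X)$, let $\langle G\rangle_m$ consist of the objects built from $G$ using finite sums, shifts, direct summands and at most $m-1$ cones. The *Rouquier dimension* $\operatorname{Rdim}X$ is the least $d$ such that $D(X)=\langle G\rangle_{d+1}$ for some $G$. For a smooth quasi-projective variety of dimension $n$, Rouquier [Ro] proved
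$$n\le \operatorname{Rdim}X\le 2n. \tag{1}$$

**Conjecture** (Orlov [Or2]). $\operatorname{Rdim}X=n$.

### Previous results

The main known cases are:

- affine varieties, projective spaces and quadrics [Ro], and quasi-affine varieties [Ol1];
- curves [Or2];
- del Pezzo and Hirzebruch surfaces, and the Fano threefolds $V_5$ and $V_{22}$ [BF, Pi];
- $\mathbb P^2$ blown up in at most nine points, in three rounds of at most three distinct points, and $\mathbb P^n$ blown up in at most three disjoint points or codimension-two linear spaces [Pi];
- varieties of dimension at most three with a suitable Weinstein mirror, including certain log Calabi–Yau surfaces [BC];
- toric varieties [FH, HHL].

Further examples, including some products, are listed in [BC]. To my knowledge, the conjecture was open for general rational surfaces and for irrational ruled surfaces, and (1) was still the best general bound (see [LP]).

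The two standard methods have known limits. The tilting criterion of Ballard and Favero fails for $\mathbb P^2$ blown up in eleven or more points [BF]. Resolutions of the diagonal cannot improve (1) even for a curve of positive genus [Ol2].

### New results

**Theorem A.** *Orlov's conjecture holds for:*

1. *every smooth surface birational to $C\times\mathbb P^1$ for a curve $C$, and hence every smooth projective surface of Kodaira dimension $-\infty$;*
2. *the blow-up of $\mathbb P^n$ at any finite set of points;*
3. *every smooth cubic threefold over $\mathbb C$;*
4. *every smooth quasi-projective $n$-fold with an effective action of an $(n-1)$-dimensional torus, if $\operatorname{char}k=0$;*
5. *every smooth projective globally F-regular variety, if $\operatorname{char}k=p>0$.*

Part 5 applies to the reductions modulo $p\gg0$ of any complex Fano manifold [SS]. By [Ta], it also applies to every smooth Fano threefold when $p>11$.

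**Theorem B.** *Every smooth projective variety of dimension $n\ge1$ satisfies $\operatorname{Rdim}X\le 2n-1$.*

We do not settle the conjecture in general. For an arbitrary smooth projective surface, for example, we obtain $\operatorname{Rdim}X\in\{2,3\}$.

The main tool is the following criterion. Let $\pi:X\to B$ be a morphism of smooth projective varieties. Fix a very ample $\mathcal O_B(1)$, and write $E(l)=E\otimes\pi^*\mathcal O_B(l)$ and $\omega=\omega_X$. Call a vector bundle $T$ on $X$ *$\pi$-tilting* if

- $R^i\pi_*(T^\vee\otimes T)=0$ for $i>0$, and
- $B$ is covered by affine opens $U$ such that $T$ generates $D(\pi^{-1}U)$ as a thick subcategory.

**Theorem C.** *Let $n=\dim X\ge 1$ and $r\ge1$. Let $T_1,T_2$ be $\pi$-tilting bundles such that, for both $L=\mathcal O_X$ and $L=\omega^{-1}$:*

- **(H1)** *$R^i\pi_*(T_1^\vee\otimes T_2\otimes L)=0$ for all $i>0$;*
- **(H2)** *$H^i(X,T_2^\vee\otimes T_1\otimes L(l))=0$ for all $i>r$ and all $l\in\mathbb Z$.*

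*Then $\operatorname{Rdim}X\le n+r-1$.*

### Related ideas

The point of view resembles that of Chan's work on $T$-duality for the conic fibrations $uv=f(z)$ [Ch]. He shows that a transform defined fibre by fibre remains usable in the presence of singular fibres. Its effect there is recorded by winding numbers, which become the degrees of line bundles on exceptional curves.

Our setting has a similar feature. A $\pi$-tilting bundle defines a fibrewise transform, and fixing it on the generic fibre does not fix its degrees on the components of the singular fibres. Theorem A(1) comes from playing two extensions of the same generic transform against each other. No symplectic geometry enters the proofs.

Theorem C draws on Orlov's cutting of sheaves on a curve by slope [Or2], on Olander's filtered argument for ghost maps [Ol1], and on the anticanonical vanishing condition of [BF]. Other borrowed constructions are credited where they appear.

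## 2. Preliminaries

All functors are derived. We write $D_{qc}(X)$ for the quasi-coherent derived category, with its standard subcategories $D^{\le a}$ and $D^{\ge a}$. By (1), only upper bounds need proof.

A morphism $f$ is a *$G$-ghost* if $\operatorname{Hom}(G[i],f)=0$ for all $i$. The next lemma is standard.

**Lemma 2.1.**

1. *If $D(Y)\to D(X)$ is an exact functor and every object of $D(X)$ is a summand of an object in its image, then $\operatorname{Rdim}X\le\operatorname{Rdim}Y$.*
2. *Let $X$ be smooth and projective. If every composite of $m$ $G$-ghosts in $D(X)$ vanishes, then $D(X)=\langle G\rangle_m$.*

*Proof.* Part 1 follows from the definition. For part 2, start with any $E_0$ and let $E_{s+1}$ be the cone of the evaluation map $\bigoplus_i\operatorname{Hom}(G[i],E_s)\otimes G[i]\to E_s$. Each map $E_s\to E_{s+1}$ is a ghost. By the octahedral axiom, the cone of $E_0\to E_m$ lies in $\langle G\rangle_m$. This map is zero, so $E_0[1]$ is a summand of its cone. ∎

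Part 1 applies to restriction to an open subset. By the projection formula, it also applies to $f_*$ whenever $f:Y\to X$ is a morphism of smooth projective varieties and $\mathcal O_X\to f_*\mathcal O_Y$ splits. This covers blow-ups in smooth centres and, by the trace map, generically finite surjections in characteristic zero.

## 3. A vanishing criterion for ghosts

Let $X$ be smooth and projective. An *aisle* $\mathcal U\subset D_{qc}(X)$ is the non-positive part of a t-structure. Thus $\mathcal U[1]\subset\mathcal U$, and each $E$ has a truncation $\tau_{\mathcal U}E\to E$ with source in $\mathcal U$ and cone in
$$\mathcal U^\perp=\{Y:\operatorname{Hom}(\mathcal U,Y)=0\}.$$
All our aisles satisfy $D^{\le-a}\subset\mathcal U\subset D^{\le a}$ for some $a$. Truncations of bounded complexes are therefore bounded.

**Proposition 3.1.** *Let $G\in D(X)$. Suppose there are such aisles $\mathcal U^s_j$, for $0\le s\le m$ and $j\in\mathbb Z$, with the following properties.*

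- **(a)** *$\mathcal U^s_{j+1}\subset\mathcal U^s_j$, and $\mathcal U^s_j\subset\mathcal U^{s+1}_j$ for $s<m$.*
- **(b)** *For $s<m$, each $A\in\mathcal U^s_j$ fits in a triangle $G'\to A\to A'$, where $G'$ is a coproduct of shifts of summands of $G$ and $A'\in\mathcal U^{s+1}_j[1]$.*
- **(c)** *$\operatorname{Hom}(Y,F)=0$ for all bounded $Y\in(\mathcal U^0_{j+1})^\perp$ and all bounded $F\in\mathcal U^m_j[m]$.*
- **(d)** *Each object of $D(X)$ lies in $\mathcal U^0_j$ for $j\ll0$ and in $(\mathcal U^0_j)^\perp$ for $j\gg0$.*

*Then $D(X)=\langle G\rangle_m$.*

*Proof.* Let $f_s:E_s\to E_{s+1}$, for $0\le s<m$, be $G$-ghosts in $D(X)$. Let $\epsilon:A^s_j\to E_s$ be the truncation for the aisle $\mathcal U^s_j[s]$. By (a) there are canonical maps $\iota:A^s_{j+1}\to A^s_j$ with $\epsilon\iota=\epsilon$.

*The ghosts lift.* By (b) there is a triangle $G'\to A^s_j\to A'$ with $A'\in\mathcal U^{s+1}_j[s+1]$. Since $f_s$ is a ghost, $f_s\epsilon$ vanishes on $G'$. It therefore factors through $A'$, and hence through the truncation $A^{s+1}_j$. This gives a lift $f_{s,j}:A^s_j\to A^{s+1}_j$ of $f_s\epsilon$.

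*The lifts are compatible.* Let $Q$ be the cone of $A^{s+1}_j\to E_{s+1}$. For $Z\in\mathcal U^s_j[s]$, property (a) gives $Z[1]\in\mathcal U^{s+1}_j[s+1]$. Hence $\operatorname{Hom}(Z,Q[-1])=0$, and
$$\operatorname{Hom}(Z,A^{s+1}_j)\to\operatorname{Hom}(Z,E_{s+1})$$
is injective. Taking $Z=A^s_{j+1}$ gives $f_{s,j}\iota=\iota f_{s,j+1}$. So the composites $h_j:A^0_j\to A^m_j$ of the lifts satisfy $h_j\iota=\iota h_{j+1}$.

*Descending induction.* By (d), $A^0_j=0$ for $j\gg0$, so $h_j=0$ for such $j$. Suppose $h_{j+1}=0$. Then $h_j$ factors through the cone $Y$ of $A^0_{j+1}\to A^0_j$. The object $A^0_{j+1}$ is also the $\mathcal U^0_{j+1}$-truncation of $A^0_j$, so $Y\in(\mathcal U^0_{j+1})^\perp$. By (c), $h_j=0$.

For $j\ll0$ we have $A^0_j=E_0$, so $f_{m-1}\cdots f_0=\epsilon h_j=0$. Now apply Lemma 2.1(2). ∎

## 4. Proofs of Theorems B and C

Let $T$ be $\pi$-tilting and let $a\in\mathbb Z$. Define $\mathcal U_T(a)$ to be the smallest subcategory of $D_{qc}(X)$ that is closed under coproducts, extensions and $[1]$, and that contains

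- $T(l)$ for all $l\ge a$, and
- $F[n]$ for all coherent sheaves $F$.

These generators are compact, so $\mathcal U_T(a)$ is an aisle [AJS]. Coherent sheaves generate the standard aisle, so
$$D^{\le-n}\subset\mathcal U_T(a)\subset D^{\le0}. \tag{2}$$
Also put
$$\mathcal V_T(a)=\{E:\operatorname{Hom}(T(l),E[i])=0\text{ for all }i>0\text{ and }l\le a\}.$$
Both families shrink as $a$ grows. The next lemma is a form of Castelnuovo–Mumford regularity.

**Lemma 4.1.** *For every sufficiently large integer $w$, the following hold for all $a$.*

1. *$\mathcal V_T(a+w)\subset\mathcal U_T(a)$.*
2. *Each $E\in\mathcal U_T(a)$ fits in a triangle $T(l)\otimes V\to E\to E'$, where $V$ is a vector space, $a-w\le l\le a$, and $E'\in\mathcal U_T(a-w)[1]$.*

*Proof.* We omit the subscript $T$. Since $T$ is $\pi$-tilting, Serre vanishing on $B$ gives $c_0\ge0$ such that $H^i(X,T^\vee\otimes T(t))=0$ for $i>0$ and $t\ge c_0$. Put $b=\dim B$ and $c=b+c_0$.

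*Step 1: $\mathcal U(a)\subset\mathcal V(a-c)$.* The right side is closed under coproducts, extensions and $[1]$, and it contains the generators of the left side.

*Step 2: for $E\in\mathcal V(a)$, the cone $E'$ of the evaluation map*
$$T(a-b)\otimes V\to E,\qquad V=\operatorname{Hom}(T(a-b),E),$$
*lies in $\mathcal V(a-c)[1]$.*

Put $M=T^\vee\otimes E$, so that $H^i(X,M(t))=0$ for $i>0$ and $t\ge-a$. Choose $b+1$ sections generating $\mathcal O_B(1)$. Their Koszul complex shows that
$$H^0(X,M(t-1))^{\oplus(b+1)}\to H^0(X,M(t))$$
is onto provided $H^i(X,M(t-1-i))=0$ for $1\le i\le b$. This holds for $t>b-a$.

Hence the evaluation map is surjective on $\operatorname{Hom}(T(l),-)$ for all $l\le a-b$. For $l\le a-c$, the groups $\operatorname{Hom}(T(l),-[i])$ with $i>0$ vanish on both its source and its target. The long exact sequence gives $\operatorname{Hom}(T(l),E'[i])=0$ for $i\ge0$ and $l\le a-c$, as claimed.

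*Step 3: $\mathcal V(a)\subset D^{\le0}$.* Keep the notation of Step 2. For a nonzero section $x$ of $\mathcal O_B(1)$, the open set $B_x=\{x\ne0\}$ is affine, and for $i>0$,
$$H^i(B_x,\pi_*M)=\operatorname{colim}_tH^i(X,M(t))=0.$$
Thus $\pi_*M$ has no cohomology in positive degrees.

Let $U\subset B$ be an affine open over which $T$ generates. By tilting theory, $R\operatorname{Hom}(T,-)$ is an equivalence from $D_{qc}(\pi^{-1}U)$ to the derived category of the ring $\Lambda=\operatorname{End}(T|_{\pi^{-1}U})$. Its inverse $-\otimes^L_\Lambda T$ preserves complexes in non-positive degrees. So $E\in D^{\le0}$.

*Step 4.* Apply Step 2 $n$ times to $E\in\mathcal V(a)$. By Step 3, $E$ is an iterated extension of an object of $D^{\le-n}$ and objects $T(l)\otimes V[i]$ with $l\ge a-nc$ and $i\ge0$. Hence $\mathcal V(a)\subset\mathcal U(a-nc)$.

Step 4 gives the first assertion, and Steps 1, 2 and 4 together give the second, for any $w\ge(n+2)c$. ∎

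**Proof of Theorem C.** Choose $w$ that works for both $T_1$ and $T_2$, and put $m=n+r$. Let $L$ be $\mathcal O_X$ or $\omega^{-1}$.

By (H2), $T_1(l)\otimes L[r]$ lies in every $\mathcal V_{T_2}(a)$. So Lemma 4.1(1) gives
$$T_1(l)\otimes L[r]\in\mathcal U_{T_2}(a)\quad\text{for all }l,a. \tag{3}$$
By (H1), Serre vanishing and Lemma 4.1(1), there is $N_0$ such that
$$T_2(l)\otimes L\in\mathcal U_{T_1}(a)\quad\text{whenever }l\ge a+N_0. \tag{4}$$

Put $N=N_0+(m+n)w$ and define
$$\mathcal U^s_{2i}=\mathcal U_{T_1}(-sw)[ri],\qquad \mathcal U^s_{2i+1}=\mathcal U_{T_2}(N-sw)[ri],$$
$$G=\bigoplus_{l=-mw}^{0}\bigl(T_1(l)\oplus T_2(N+l)\bigr).$$

We check the hypotheses of Proposition 3.1. Property (a) is checked on generators, using (3) and (4) with $L=\mathcal O_X$. Property (b) is Lemma 4.1(2). Property (d) follows from (2), because $r\ge1$.

For (c), shifting reduces us to $j=0$ and $j=1$. Put $(T,a)=(T_1,0)$ if $j=0$, and $(T,a)=(T_2,N)$ if $j=1$. By (3) and (4) respectively,
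$$T(l)\otimes\omega^{-1}[r]\in\mathcal U^0_{j+1}\quad\text{for }l\ge a-(m+n)w. \tag{5}$$

Let $Y\in(\mathcal U^0_{j+1})^\perp$ and $F\in\mathcal U_T(a-mw)[m]$ be bounded. Apply Lemma 4.1(2) $n$ times. This writes $F$ as an iterated extension of

- objects $T(l)\otimes V[m+i]$ with $i\ge0$ and $l\ge a-(m+n)w$, and
- one bounded object $F'\in D^{\le-m-n}$.

For the objects of the first kind, Grothendieck duality for $X\to\operatorname{Spec}k$ gives
$$\operatorname{Hom}\bigl(Y,T(l)\otimes V[m+i]\bigr)=\operatorname{Hom}_k\bigl(\operatorname{Hom}(T(l)\otimes\omega^{-1}[r+i],Y),V\bigr).$$
This vanishes by (5).

By (2), $\mathcal U^0_{j+1}\supset D^{\le-m}$, so $Y\in D^{\ge1-m}$. Quasi-coherent sheaves on a smooth $n$-fold have injective dimension at most $n$, so $\operatorname{Hom}(Y,F')=0$. This proves (c).

Therefore $D(X)=\langle G\rangle_{n+r}$. ∎

**Proof of Theorem B.** Take $B=X$, $\pi=\mathrm{id}$, $T_1=T_2=\mathcal O_X$ and $r=n$. ∎

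**Corollary 4.2.** *Suppose $B$ is a curve, $T$ is $\pi$-tilting, and $R^i\pi_*(T^\vee\otimes T\otimes\omega^{-1})=0$ for $i>0$. Then $\operatorname{Rdim}X=n$. In particular, $\operatorname{Rdim}(C\times(\mathbb P^1)^d)=d+1$ for every smooth projective curve $C$.*

*Proof.* Take $T_1=T_2=T$ and $r=1$. Condition (H2) follows from the Leray spectral sequence. For the product, use the pullback of $(\mathcal O\oplus\mathcal O(1))^{\boxtimes d}$. ∎

## 5. Fibrations over curves

In this section $C$ is a smooth projective curve, and $\pi:X\to C$ satisfies $\pi_*\mathcal O_X=\mathcal O_C$ in the derived sense. We use a relative form of the universal extensions of [VdB, HP2].

**Lemma 5.1.** *Let $P$ be a vector bundle and $L$ a line bundle on $X$, with $R^i\pi_*(P^\vee\otimes L)=0$ for $i\ge2$. Then there is an extension*
$$0\to L\otimes\pi^*W\to P'\to P\to0,$$
*with $W$ a vector bundle on $C$, such that $R^i\pi_*(P'^\vee\otimes L)=0$ for $i>0$.*

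*Proof.* Choose a surjection $W^\vee\to R^1\pi_*(P^\vee\otimes L)$. Since $C$ is a curve, the Leray spectral sequence lifts it to a class in $H^1(X,P^\vee\otimes L\otimes\pi^*W)$. Let $P'$ be the corresponding extension. Push forward the sequence
$$0\to P^\vee\otimes L\to P'^\vee\otimes L\to\pi^*W^\vee\to0.$$
The connecting map is the chosen surjection up to sign, and $\pi^*W^\vee$ has no higher direct images. ∎

### 5.1. Ruled surfaces: proof of Theorem A(1)

Compactify the surface and resolve its birational map to $C\times\mathbb P^1$. By Lemma 2.1(1), we may assume that $X$ is obtained from $C\times\mathbb P^1$ by successive point blow-ups. The projection $\pi:X\to C$ has one-dimensional fibres, so $R^2\pi_*$ vanishes on coherent sheaves. The singular fibres may be arbitrary, and need not be reduced.

Let $\sigma\subset X$ be the strict transform of $C\times\{0\}$. It is a section of $\pi$. The sequence $0\to\mathcal O(-\sigma)\to\mathcal O\to\mathcal O_\sigma\to0$ gives $\pi_*\mathcal O(-\sigma)=0$, and duality then gives $\pi_*\omega(\sigma)=0$. Using also $0\to\mathcal O\to\mathcal O(\sigma)\to\mathcal O_\sigma(\sigma)\to0$, we obtain
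$$R^1\pi_*\omega(\sigma)=0,\qquad R^1\pi_*\mathcal O(\sigma)=0. \tag{6}$$

*A tilting bundle.* We follow Van den Bergh [VdB]. Let $A$ be a very ample line bundle on $X$. Lemma 5.1 gives an extension $0\to\pi^*W\to M\to A\to0$ with $R^1\pi_*M^\vee=0$. Put $T=\mathcal O\oplus M$.

Since $R^1\pi_*\mathcal O=0$, the bundle $T$ is globally generated over each affine open of $C$. Since $R^2\pi_*=0$, it follows that for every vector bundle $F$,
$$R^1\pi_*F=0\ \Longrightarrow\ R^1\pi_*(T\otimes F)=0. \tag{7}$$
In particular $R^1\pi_*(T\otimes T^\vee)=0$.

Each point of $C$ has an affine neighbourhood $U$ over which two sections generate $A$. Over $U$ we then have exact sequences
$$0\to A^{i-1}\to(A^i)^{\oplus2}\to A^{i+1}\to0.$$
The thick subcategory of $D(\pi^{-1}U)$ generated by $T$ contains $\mathcal O$ and $A$, hence all powers of $A$, hence everything. Thus $T$ is $\pi$-tilting. So is any twist of $T^\vee$ by a line bundle.

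*The two bundles.* Set
$$T_2=T,\qquad T_1=T^\vee\otimes\omega^{-1}(-\sigma).$$
Then
$$T_1^\vee\otimes T_2=T\otimes T\otimes\omega(\sigma),\qquad T_1^\vee\otimes T_2\otimes\omega^{-1}=T\otimes T\otimes\mathcal O(\sigma).$$
So (H1) follows from (6) and (7).

On the generic fibre $\mathbb P^1_{k(C)}$, the bundle $T$ is globally generated and $H^1(T^\vee)=0$. It is therefore a sum of line bundles of degrees $0$ and $1$. The same holds for $T_1$, because $\omega^{-1}(-\sigma)$ has degree $1$ there.

For $L=\mathcal O$ or $\omega^{-1}$, it follows that $F=T_2^\vee\otimes T_1\otimes L(l)$ restricts on the generic fibre to a sum of line bundles of degree at least $-1$. Hence $R^1\pi_*F$ is torsion, and
$$H^2(X,F)=H^1(C,R^1\pi_*F)=0.$$
This is (H2) with $r=1$. Theorem C gives $\operatorname{Rdim}X\le2$. ∎

### 5.2. Blow-ups of projective space: proof of Theorem A(2)

Let $S\subset\mathbb P^n$ be finite, with $n\ge2$, and put $d=n-1$. Choose a codimension-two linear space $\Pi$, disjoint from $S$, such that projection from $\Pi$ is injective on $S$. Then $Z=\operatorname{Bl}_\Pi\mathbb P^n$ is a $\mathbb P^d$-bundle over $C=\mathbb P^1$, and the points of $S$ lie in distinct fibres. By Lemma 2.1(1), it suffices to treat $X=\operatorname{Bl}_SZ$.

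Let $H$ be the hyperplane class and $E$ the full exceptional divisor of $X\to Z$. Up to a pullback from $C$, we have $\omega^{-1}=\mathcal O((d+1)H-dE)$. We claim that
$$R^{>0}\pi_*\mathcal O(aH-bE)=0\quad\text{if }a\ge-d\text{ and }-d\le b\le\max(0,a+1). \tag{8}$$

For $-d\le b\le0$, the derived pushforward to $Z$ is $\mathcal O_Z(aH)$, and (8) follows. For $1\le b\le a+1$, it is $I_S^b(aH)$. In that case we need the local sections of $\mathcal O_Z(aH)$ over $C$ to surject onto $\mathcal O_Z/I_S^b$. Near a point of $S$, take a parameter $t$ on $C$ and affine fibre coordinates $x_1,\dots,x_d$. These sections are the polynomials in $x$ of degree at most $a$ with coefficients in $\mathcal O_C$. They surject onto $\mathcal O/(t,x)^b$ because $a\ge b-1$. This proves (8).

Put
$$T=\bigoplus_{i=0}^d\mathcal O(iH-iE)\ \oplus\ \bigoplus_{i=1}^d\mathcal O(iH-(i-1)E).$$
The summands of $T^\vee\otimes T$ have the form $\mathcal O(aH-bE)$ with $|a|,|b|\le d$ and $b\le a+1$. So (8) applies to them and to their twists by $\omega^{-1}$.

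It remains to check generation over an affine open of $C$. The cokernels of the maps $\mathcal O(iH-iE)\to\mathcal O(iH-(i-1)E)$ are $\mathcal O_E,\dots,\mathcal O_E(d-1)$. The thick subcategory generated by $T$ contains these sheaves, so it also contains $\mathcal O(iH-dE)$ for $0\le i\le d$. After twisting by $\mathcal O(dE)$, these objects become
$$\mathcal O_E(-d),\dots,\mathcal O_E(-1),\ \mathcal O,\mathcal O(H),\dots,\mathcal O(dH).$$
They generate, by Orlov's blow-up and projective bundle decompositions [Or1]. Corollary 4.2 now applies. ∎

### 5.3. Cubic threefolds: proof of Theorem A(3)

*Step 1: a smooth family of surfaces.* Let $V\subset\mathbb P^4_{\mathbb C}$ be a smooth cubic. A Lefschetz pencil gives a fibration $\widetilde V\to\mathbb P^1$ by cubic surfaces, each with at most one node. The monodromy on the Picard lattice $\Lambda$ of a smooth fibre is finite. Choose a finite cover $C\to\mathbb P^1$ that kills it, and put $V'=\widetilde V\times_{\mathbb P^1}C$.

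The 27 lines now sweep out Weil divisors on $V'$ whose classes generate $\Lambda$. Fix a standard basis $h,e_1,\dots,e_6$ of $\Lambda$. The positive roots are
$$e_i-e_j\ \ (i<j),\qquad h-e_i-e_j-e_l\ \ (i<j<l),\qquad 2h-\textstyle\sum_i e_i.$$
Choose a Weil divisor $A$ on $V'$ whose class pairs positively with every positive root.

A Picard–Lefschetz reflection has order two, so $C\to\mathbb P^1$ has even ramification over each critical value. Each singularity of $V'$ is therefore analytically $x^2+y^2+z^2=t^{2q}$ for some $q\ge1$. It has two small resolutions, and each resolves the family simultaneously [At]. Their exceptional curves give opposite roots in $\Lambda$.

At each singular point choose the resolution whose root is positive. This gives a compact complex manifold $X$ with a smooth map $\pi:X\to C$. The strict transform of $A$ is ample relative to $X\to V'$, so $X$ is projective. The map $X\to V$ is generically finite and surjective, so it suffices to prove $\operatorname{Rdim}X\le3$. Every class in $\Lambda$ comes from a line bundle on $X$.

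*Step 2: a relative exceptional collection.* Each fibre $S$ of $\pi$ is a weak del Pezzo surface of degree 3 whose $(-2)$-curves are positive roots.

On a weak del Pezzo surface, a class $e$ with $e^2=e\cdot K=-1$ is a $(-1)$-curve if it pairs non-negatively with every $(-2)$-curve [Do, §8.2]. So $e_6$ is a $(-1)$-curve. Contracting it gives a weak del Pezzo surface whose $(-2)$-curves are positive roots not involving $e_6$. Repeating the argument shows that $S$ is an iterated blow-up of $\mathbb P^2$, with total exceptional classes $e_1,\dots,e_6$ in this order.

We use the augmentation of Hille and Perling [HP1], which is a mutation of Orlov's blow-up decomposition. If $(L_1,\dots,L_q)$ is a full exceptional collection of line bundles on a surface, and $e$ is the exceptional curve of a point blow-up, then for any $i$,
$$(L_1(e),\dots,L_{i-1}(e),L_i,L_i(e),L_{i+1},\dots,L_q)$$
is a full exceptional collection on the blow-up.

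Start with the classes $(0,h,2h)$. For $j=1,2,3$, augment at $h$ and twist by $-e_j$. For $j=4,5,6$, augment at $0$. Finally, use Serre duality to move $0$ to the end, where it becomes $-K$. The result is a full exceptional collection on every fibre:
$$e_6,\ e_5,\ e_4,\quad h-e_1,\ h-e_2,\ h-e_3,\quad h,\ 2h-e_1-e_2-e_3,\ -K.$$
On smooth cubics this is a three-block collection in the sense of [KN].

Let $L_1,\dots,L_9$ be line bundles on $X$ with these classes. Their anticanonical degrees on $S$ lie in $\{1,2,3\}$. So $K+L_i-L_j$ has negative anticanonical degree, and Serre duality gives $\operatorname{Ext}^2_S(L_i,L_j)=0$. By base change,
$$\pi_*(L_j^\vee\otimes L_i)=0\ \text{ for }j>i,\qquad R^2\pi_*(L_i^\vee\otimes L_j)=0\ \text{ for all }i,j. \tag{9}$$

Over an affine open of $C$, the $L_i$ generate an admissible subcategory. An object in its orthogonal restricts to zero on every fibre, by base change and fullness, and so is zero. Thus the $L_i$ generate.

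*Step 3: a tilting bundle.* Start with $P=L_i$ and apply Lemma 5.1 successively with $L=L_{i+1},\dots,L_9$. Call the result $P_i$. By (9), the lemma applies at each stage, and the stage using $L_j$ does not change $\pi_*(P^\vee\otimes L_{j'})$ for $j'<j$. Hence $R^{>0}\pi_*(P_i^\vee\otimes L_j)=0$ for all $i,j$.

The bundle $T=\bigoplus_iP_i$ is filtered by bundles $L_j\otimes\pi^*W$, so $R^{>0}\pi_*(T^\vee\otimes T)=0$. By descending induction on $i$, it generates each $L_i$ over affine opens of $C$. Thus $T$ is $\pi$-tilting.

*Step 4: the anticanonical twist.* Put $F=(T^\vee\otimes T)|_S$. Base change gives $H^{>0}(S,F)=0$. Let $\Gamma\in|-K_S|$ be a smooth elliptic curve, obtained as a general hyperplane section of the cubic surface.

The bundle $F(\Gamma)|_\Gamma$ is filtered by line bundles of degree at least $3-2=1$, so it has no higher cohomology. The sequence
$$0\to F\to F(\Gamma)\to F(\Gamma)|_\Gamma\to0$$
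gives $H^{>0}(S,F\otimes\omega_S^{-1})=0$. This holds for every fibre, so Corollary 4.2 applies. ∎

## 6. Ramified covers and Frobenius

For a generically finite separable morphism $\varphi$ between smooth varieties of the same dimension, write $R_\varphi$ for its ramification divisor.

The following lemma abstracts the use of the toric Frobenius in [BDM, FH, HHL]. The inequality $R_\varphi\le R_f$, through which we apply it in characteristic zero, is the condition in Voisin's K-correspondences [Vo].

**Lemma 6.1.** *Let $X,Y,P$ be smooth projective $n$-folds. Let $\varphi:Y\to P$ be generically finite and separable. Let $f:Y\to X$ be a proper morphism of schemes such that the natural map $\mathcal O_X\to f_*\mathcal O_Y(R_\varphi)$ splits in $D(X)$. Then $\operatorname{Rdim}X\le\operatorname{Rdim}P$.*

*Proof.* Put $R=R_\varphi$. The right adjoint of $\varphi_*$ is $\varphi^!=\varphi^*(-)\otimes\mathcal O_Y(R)$. The unit of this adjunction and the counit of $(\varphi^*,\varphi_*)$ give a natural transformation
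$$\alpha_F:F\to\varphi^!\varphi_*F=(\varphi^*\varphi_*F)(R)\to F(R).$$

Over the dense open subset of $P$ where $\varphi$ is finite étale, the canonical section trivializes $\mathcal O_Y(R)$ and $\alpha_F$ is the identity. Indeed, étale locally the cover is trivial, and on the $i$-th sheet $\alpha_F$ is the composite $F_i\to\bigoplus_jF_j\to F_i$. A map of vector bundles is determined on a dense open set. So when $F$ is a vector bundle, $\alpha_F$ is multiplication by the canonical section.

Let $\rho:f_*\mathcal O_Y(R)\to\mathcal O_X$ be a splitting. For $E\in D(X)$ consider
$$\eta_E:E\to f_*f^*E\xrightarrow{f_*\alpha}f_*\bigl((f^*E)(R)\bigr)\cong E\otimes f_*\mathcal O_Y(R)\xrightarrow{1\otimes\rho}E.$$
This is a natural transformation of exact functors, and it is the identity on vector bundles. Vector bundles generate $D(X)$, so $\eta_E$ is an isomorphism for every $E$.

By construction, $\eta_E$ factors through $f_*\varphi^!(\varphi_*f^*E)$. Lemma 2.1(1) therefore applies to $f_*\varphi^!:D(P)\to D(X)$. ∎

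### 6.1. F-regular varieties: proof of Theorem A(5)

Global F-regularity means that for every effective divisor $R$, the map $\mathcal O_X\to\mathrm{Fr}^e_*\mathcal O_X(R)$ splits for some $e>0$. Here $\mathrm{Fr}$ is the absolute Frobenius, which is finite because $k$ is perfect.

A general linear projection gives a finite separable map $\varphi:X\to\mathbb P^n$. Apply Lemma 6.1 with $Y=X$ and $f=\mathrm{Fr}^e$, where $e$ is chosen for $R=R_\varphi$. We get $\operatorname{Rdim}X\le\operatorname{Rdim}\mathbb P^n=n$. ∎

### 6.2. Torus actions: proof of Theorem A(4)

Put $d=n-1$ and $\mathbb T=\mathbb G_m^d$. By Rosenlicht's theorem and Hilbert 90, $X$ is equivariantly birational to $C\times\mathbb T$ for a smooth projective curve $C$. By equivariant completion, equivariant resolution and Lemma 2.1(1), we may assume that $X$ is projective and has an equivariant birational morphism
$$\beta:X\to Q=C\times(\mathbb P^1)^d.$$
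Let $\pi:X\to C$ be the projection, and let $z_1,\dots,z_d$ be the coordinates on $\mathbb T$.

Choose a non-empty finite set $\Sigma\subset C$ with two properties:

- $\beta$ is an isomorphism over $(C\setminus\Sigma)\times\mathbb T$;
- every $\beta$-exceptional divisor that does not dominate $C$ maps into $\Sigma$.

Let $\Delta\subset Q$ be the reduced divisor complementary to $(C\setminus\Sigma)\times\mathbb T$.

*Claim: for every $\beta$-exceptional prime divisor $E$, we have $\operatorname{ord}_ER_\beta<\operatorname{ord}_E\beta^*\Delta$.*

Take a general point $x\in E$ and a local parameter $t$ at $\pi(x)$. Put $\theta=dt$ if $E$ dominates $C$, and $\theta=dt/t$ otherwise. The form
$$\Omega=\theta\wedge\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_d}{z_d}$$
generates $\omega_Q(\Delta)$ near $\beta(x)$. So
$$\operatorname{ord}_E\beta^*\Omega=\operatorname{ord}_ER_\beta-\operatorname{ord}_E\beta^*\Delta,$$
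and we must show that $\beta^*\Omega$ has a pole along $E$.

Let $\xi$ be the wedge product of the $d$ vector fields generating the action. It is regular on $X$, and its contraction with $\beta^*\Omega$ is $\pm\pi^*\theta$. There are two cases.

- If $E$ lies in a fibre, then $\pi^*\theta$ has a pole along $E$, since the characteristic is zero.
- If $E$ dominates $C$, then $\pi^*\theta$ is nonzero at $x$. The divisor $E$ is $\mathbb T$-stable, and its orbits lie in the $(d-1)$-dimensional fibres of $E\to C$. So $\xi$ vanishes at $x$.

In neither case can $\beta^*\Omega$ be regular at $x$. This proves the claim.

By the claim, there is an integer $N\ge1$ with
$$R_\beta\le\bigl(1-\tfrac1N\bigr)\beta^*\Delta.$$
Let $C'\to C$ be the smooth cover obtained by adjoining an $N$-th root of a rational function with a simple zero at each point of $\Sigma$. Let
$$g:P=C'\times(\mathbb P^1)^d\to Q$$
be given by this cover and by $z_i\mapsto z_i^N$. It has ramification index $N$ along every component of $g^{-1}\Delta$, so $R_g\ge(1-\frac1N)g^*\Delta$.

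Resolve the rational map $P\dashrightarrow X$. We obtain a smooth projective $Y$, a birational morphism $\varphi:Y\to P$, and a generically finite morphism $f:Y\to X$ with $\beta f=g\varphi$. The chain rule gives
$$R_f+f^*R_\beta=R_\varphi+\varphi^*R_g.$$
We also have
$$\varphi^*R_g\ge\bigl(1-\tfrac1N\bigr)f^*\beta^*\Delta\ge f^*R_\beta.$$
Therefore $R_\varphi\le R_f$.

The composite
$$\mathcal O_X\to f_*\mathcal O_Y(R_\varphi)\to f_*\mathcal O_Y(R_f)=f_*f^!\mathcal O_X\xrightarrow{\mathrm{tr}}\mathcal O_X$$
is multiplication by $\deg f\ne0$, as one checks where $f$ is finite étale. So the first map splits. Lemma 6.1 and Corollary 4.2 give
$$\operatorname{Rdim}X\le\operatorname{Rdim}\bigl(C'\times(\mathbb P^1)^d\bigr)=n.\qquad∎$$

## References

- [AJS] L. Alonso Tarrío, A. Jeremías López, M. J. Souto Salorio, *Construction of t-structures and equivalences of derived categories*, Trans. Amer. Math. Soc. 355 (2003).
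- [At] M. F. Atiyah, *On analytic surfaces with double points*, Proc. Roy. Soc. London A 247 (1958).
- [BC] S. Bai, L. Côté, *On the Rouquier dimension of wrapped Fukaya categories and a conjecture of Orlov*, arXiv:2110.10663.
- [BDM] M. Ballard, A. Duncan, P. McFaddin, *The toric Frobenius morphism and a conjecture of Orlov*, arXiv:1709.07128.
- [BF] M. Ballard, D. Favero, *Hochschild dimensions of tilting objects*, Int. Math. Res. Not. (2012).
- [Ch] K. Chan, *Homological mirror symmetry for $A_n$-resolutions as a $T$-duality*, J. London Math. Soc. 87 (2013).
- [Do] I. Dolgachev, *Classical Algebraic Geometry*, Cambridge Univ. Press, 2012.
- [FH] D. Favero, J. Huang, *Rouquier dimension is Krull dimension for normal toric varieties*, arXiv:2302.09158.
- [HHL] A. Hanlon, J. Hicks, O. Lazarev, *Resolutions of toric subvarieties by line bundles and applications*, arXiv:2303.03763.
- [HP1] L. Hille, M. Perling, *Exceptional sequences of invertible sheaves on rational surfaces*, Compos. Math. 147 (2011).
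- [HP2] L. Hille, M. Perling, *Tilting bundles on rational surfaces and quasi-hereditary algebras*, Ann. Inst. Fourier 64 (2014).
- [KN] B. Karpov, D. Nogin, *Three-block exceptional collections over del Pezzo surfaces*, Izv. Math. 62 (1998).
- [LP] P. Lank, F. Peng, *Remarks on diagonal dimension for algebraic stacks*, arXiv:2605.13416.
- [Ol1] N. Olander, *The Rouquier dimension of quasi-affine schemes*, arXiv:2108.12005.
- [Ol2] N. Olander, *The diagonal dimension of curves*, arXiv:2106.15657.
- [Or1] D. Orlov, *Projective bundles, monoidal transformations, and derived categories of coherent sheaves*, Russian Acad. Sci. Izv. Math. 41 (1993).
- [Or2] D. Orlov, *Remarks on generators and dimensions of triangulated categories*, Moscow Math. J. 9 (2009).
- [Pi] D. Pirozhkov, *Rouquier dimension of some blow-ups*, arXiv:1908.08283.
- [Ro] R. Rouquier, *Dimensions of triangulated categories*, J. K-Theory 1 (2008).
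- [SS] K. Schwede, K. E. Smith, *Globally F-regular and log Fano varieties*, Adv. Math. 224 (2010).
- [Ta] H. Tanaka, *Frobenius splitting for Fano threefolds*, arXiv:2609.23639.
- [VdB] M. Van den Bergh, *Three-dimensional flops and noncommutative rings*, Duke Math. J. 122 (2004).
- [Vo] C. Voisin, *Intrinsic pseudo-volume forms and K-correspondences*, in The Fano Conference, Turin, 2004.
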